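\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title[Pointwise pinching and horospherical foliations]{Pointwise pinching and the modulus of continuity of horospherical foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian manifold of negative curvature such that, at each point, the ratio of any two sectional curvatures is at least $a\in(0,1)$. We prove that the stable and unstable bundles of the geodesic flow lie in the H\"older--Zygmund class of order $2\sqrt a$. Hence they are $C^1$ when $a>1/4$, which answers a question asked by Hirsch and Pugh in 1975. We also find the optimal modulus of continuity at $a=1/4$. It is $h|\log h|$ under pointwise pinching, and $h\sqrt{|\log h|}$ when $-4\le K\le -1$. In particular, there is a smooth closed $3$-manifold with $-4\le K\le-1$ whose stable and unstable bundles are not Lipschitz.
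\end{abstract}
\maketitle

\section{Introduction and statement of the results}

In 1939 E. Hopf \cite{hopf} proved that the geodesic flow of a closed surface of negative curvature is ergodic. His argument uses the fact that the horocycle foliations are $C^1$. In higher dimensions Anosov \cite{anosov} had to work with foliations whose tangent bundles are only known to be H\"older continuous. Green \cite{green} and Hirsch and Pugh \cite{hp} later recovered $C^1$ regularity when the sectional curvature $K$ satisfies $-4<K\le -1$.

There are two ways to bound the variation of the curvature. A closed manifold of negative curvature is \emph{absolutely $a$-pinched} if
$$|K(P)|\ge a\,|K(P')|$$
for all tangent planes $P$ and $P'$. It is \emph{pointwise} (or \emph{relatively}) \emph{$a$-pinched} if this holds whenever $P$ and $P'$ are based at the same point. Every surface is pointwise $1$-pinched. Hirsch and Pugh \cite{hp} asked whether pointwise $a$-pinching with $a>1/4$ implies that the horospherical foliations are $C^1$. A positive answer contains both Hopf's regularity theorem and their own.

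Hasselblatt \cite{has1} showed that absolute $a$-pinching gives regularity of order $2\sqrt a$, with modulus of continuity $h|\log h|$ when $a=1/4$. Under pointwise $a$-pinching he obtained the order $2a$ \cite{has2}, so that $a>1/2$ suffices for $C^1$ regularity. This exponent comes from a pointwise comparison of solutions of the Riccati equation. Gerber, Hasselblatt and Keesing \cite{ghk} showed that this comparison is optimal in general, and refined it under further assumptions. To our knowledge the question of Hirsch and Pugh has remained open.

Let $\phi_t$ be the geodesic flow on the unit tangent bundle $SM$, and let $X$ be its generator. For $v\in SM$ let $\cR(v)$ be the symmetric operator on $v^\perp$ such that $\langle \cR(v)w,w\rangle=-K(v,w)$ for unit vectors $w$. We identify a vector in $TSM$ with the initial data $(J,J')$ of a Jacobi field. The unstable and stable bundles, which are tangent to the horospherical foliations, are
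$$E^u(v)=\{(w,U(v)w): w\perp v\},\qquad E^s(v)=\{(w,-U(-v)w): w\perp v\}.$$
Here $U$ is continuous, symmetric and positive definite, and it solves the Riccati equation
\begin{equation}\label{ric}
\nabla_XU+U^2=\cR
\end{equation}
(see \cite{eberlein}). So $E^u$, $E^s$ and $U$ have the same regularity. Our standing hypothesis is
\begin{itemize}
\item[\bf (A)] $M$ is a closed $C^\infty$ Riemannian manifold of negative curvature and dimension at least two, which is pointwise $a$-pinched with $0<a<1$.
\end{itemize}

For $0<\alpha<2$ let $\Lambda_\alpha$ be the H\"older--Zygmund class, read in smooth local coordinates. It is $C^{0,\alpha}$ if $\alpha<1$ and $C^{1,\alpha-1}$ if $\alpha>1$. The class $\Lambda_1$ consists of the continuous functions with $F(x+y)+F(x-y)-2F(x)=O(|y|)$.

\begin{theorem}[Regularity under pointwise pinching]\label{main}
The bundles $E^u$ and $E^s$ belong to $\Lambda_{2\sqrt a}$.
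\end{theorem}

\begin{corollary}\label{corhp}
If $a>1/4$, then $E^u$, $E^s$ and the horospherical foliations are of class $C^1$.
\end{corollary}

At the critical value $a=1/4$ the two kinds of pinching behave differently. Fix a smooth metric on the Grassmann bundle of $TSM$ and put
$$\mu(h)=\sup\{\operatorname{dist}(E^u(v),E^u(w)) : d(v,w)\le h\}.$$

\begin{theorem}[Modulus of continuity at the critical pinching]\label{crit}
As $h\to0$, the following estimates hold.
\begin{itemize}
\item[(i)] If $M$ is pointwise $1/4$-pinched, then $\mu(h)=O(h|\log h|)$.
\item[(ii)] If $M$ is absolutely $1/4$-pinched, then $\mu(h)=O(h\sqrt{|\log h|})$.
\end{itemize}
\end{theorem}

None of these estimates can be improved.

\begin{theorem}[Optimality]\label{sharp}
There is a closed $3$-manifold that carries $C^\infty$ metrics of negative curvature of each of the following kinds.
\begin{itemize}
\item[(i)] A pointwise $1/4$-pinched metric with $\liminf_{h\to0}\mu(h)/(h|\log h|)>0$.
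\item[(ii)] Given any positive function $\omega$ with $\lim_{h\to0}\omega(h)=0$, a metric with $-4\le K\le-1$ and
$$\limsup_{h\to0}\frac{\mu(h)}{\omega(h)\,h\sqrt{|\log h|}}=\infty.$$
\item[(iii)] Given $a\in(0,1)$ with $a\ne1/4$, an absolutely $a$-pinched metric such that $E^u\notin\Lambda_\beta$ for every $\beta\in(2\sqrt a,2)$.
\end{itemize}
\end{theorem}

The choice $\omega(h)=|\log h|^{-1/2}$ shows that strict pinching is needed even in the original theorem of Green, Hirsch and Pugh.

\begin{corollary}\label{cornonlip}
There is a closed $3$-manifold with $-4\le K\le-1$ whose stable and unstable bundles are not Lipschitz.
\end{corollary}

\begin{remark}
We treat (\ref{ric}) by the method that de Lima and Smania \cite{ls} used for the twisted cohomological equation $v=\alpha\circ f-Df\cdot\alpha$ over an expanding circle map $f$. They stop the series for $\alpha$ at the time $N(x,h)$ when an interval of length $h$ has grown to unit size. The Newton quotient of $\alpha$ is then a Birkhoff sum of length $N(x,h)$, up to a bounded error. This gives Zygmund regularity, and it lets periodic orbits detect the failure of differentiability. Proposition \ref{newton} is the corresponding formula for $U$, and we derive all our regularity estimates and both critical examples from it. The modulus $h\sqrt{|\log h|}$ appears in \cite{ls} through a central limit theorem. Here it comes from the Cauchy--Schwarz inequality.
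\end{remark}

\begin{remark}
The passage from bounds on expansion rates to H\"older regularity is classical \cite{hps,has1}, and it could also be used to deduce Corollary \ref{corhp} from Proposition \ref{rates}. The new ingredient there is Lemma \ref{harnack}: the comparison that fails pointwise holds after integration along a geodesic. Obstructions to regularity at periodic orbits go back to Anosov \cite{anosov}, Hurder and Katok \cite{hk} and Hasselblatt \cite{has1}. In particular, low regularity of the kind in Theorem \ref{sharp}(iii) is known from \cite{has1}. We include that part because our construction gives it in a few lines.
\end{remark}

\begin{remark}
The metric in Corollary \ref{cornonlip} is built with infinitely many bump functions. We do not know whether there is a real analytic example.
\end{remark}

\section{Comparing the extreme rates of expansion}\label{secrates}

From now on $s=a^{-1/2}>1$ and $\alpha=2/s=2\sqrt a$. The letter $C$ stands for constants that may depend on the manifold and the equation, but not on points, times or increments. Fix a positive Lipschitz function $k$ on $M$ such that
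\begin{equation}\label{pinch}
k(x)\le |K(P)|\le s^2k(x)\qquad\text{for every plane } P\subset T_xM.
\end{equation}
By (A) we may take $k(x)=\min_{P\subset T_xM}|K(P)|$.

Let $\kappa\colon\R\to[b^2,B^2]$ be continuous, with $0<b\le B$. The interval $[b,B]$ is forward invariant for the equation $y'+y^2=\kappa$, and two solutions in it approach each other at least at the rate $e^{-2bt}$. So exactly one solution is defined on $\R$ and takes values in $[b,B]$. Applying this along each geodesic, we get functions $u$ and $\bar u$ on $SM$, bounded above and away from zero, with
$$Xu+u^2=k,\qquad X\bar u+\bar u^2=s^2k.$$
Put
\begin{equation}\label{defL}
L(v,t)=\int_0^tu(\phi_{-\tau}v)\,d\tau .
\end{equation}
This single quantity controls both the contraction in (\ref{ric}) and the separation of orbits.

\begin{proposition}\label{rates}
The function $u$ is H\"older continuous, $U\ge u$, and
\begin{equation}\label{growth}
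\|D\phi_{-t}(v)\|\le Ce^{sL(v,t)}\qquad\text{for all $v$ and all } t\ge0 .
\end{equation}
\end{proposition}

The proof rests on two lemmas, of which the first is standard.

\begin{lemma}\label{comp}
We have $u\le U\le\bar u$, and $u$ is H\"older continuous.
\end{lemma}

\begin{proof}
In a parallel frame along a geodesic, $Z=U-u$ is bounded and satisfies
$$Z'+AZ+ZA=\cR-k\ge0,\qquad A=\tfrac12(U+u).$$
Since $A$ is uniformly positive, we may apply variation of constants from time $-\infty$. This writes $Z$ as an integral of matrices of the form $P(\cR-k)P^T$, so $Z\ge0$. The same argument applies to $\bar u-U$.

Let $b=\min u$. Subtract the equations for $u$ along the orbits of $v$ and $w$, and use $d(\phi_{-t}v,\phi_{-t}w)\le e^{C_1t}d(v,w)$. For every $T>0$ we get
$$|u(v)-u(w)|\le Ce^{-2bT}+Ce^{C_1T}d(v,w).$$
For $d(v,w)<1$, choose $T=|\log d(v,w)|/(2C_1)$.
\end{proof}

\begin{lemma}[Integrated comparison]\label{harnack}
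Along every geodesic, and for all $t_1<t_2$,
$$\int_{t_1}^{t_2}\bar u\,dt\le s\int_{t_1}^{t_2}u\,dt+C .$$
\end{lemma}

\begin{proof}
Let $z=s^2u-\bar u$. The function $k$ cancels from its derivative:
\begin{equation}\label{zeq}
z'=\bar u^2-s^2u^2=-(\bar u+s^2u)z+(s^4-s^2)u^2 .
\end{equation}
Since $z$ is bounded,
$$z(t)=(s^4-s^2)\int_{-\infty}^tu(\tau)^2\exp\Big(-\int_\tau^t(\bar u+s^2u)\Big)\,d\tau .$$
Hence $1/C\le z\le C$. Now $2z-(s-1)(su+\bar u)=(s+1)(su-\bar u)$, so the first equality in (\ref{zeq}) gives
\begin{align*}
su-\bar u+\frac{s-1}{2}(\log z)'&=(su-\bar u)\Big(1-\frac{(s-1)(su+\bar u)}{2z}\Big)\\
&=\frac{(s+1)(su-\bar u)^2}{2z}\ge0 .
\end{align*}
Integrate from $t_1$ to $t_2$ and use that $\log z$ is bounded.
\end{proof}

\begin{remark}
The inequality $z>0$ is the pointwise comparison $\bar u\le s^2u$, which leads to the exponent $2a$. The gain from $s^2$ to $s$ has a simple explanation when $k$ is periodic along the geodesic. The mean of $\bar u$ is then the Lyapunov exponent $\lambda(s)$ of $y''=s^2ky$. As in the spectral theory of Johnson and Moser \cite{jm}, $\lambda$ is positive and harmonic on the half-plane $\operatorname{Re}s>0$. Harnack's inequality gives $\lambda(s)\le s\lambda(1)$ for $s\ge1$. Lemma \ref{harnack} is a finite-time version of this fact.
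\end{remark}

\begin{proof}[Proof of Proposition \ref{rates}]
Only (\ref{growth}) remains to be shown. The splitting $\R X\oplus E^u\oplus E^s$ is continuous, and $D\phi_{-t}$ is uniformly bounded on $\R X\oplus E^u$ for $t\ge 0$. So it suffices to consider a stable Jacobi field $J$. Put $\bar u_-(v)=\bar u(-v)$. Lemma \ref{comp} gives $|J'|\le\bar u_-|J|$, and therefore
$$|J(-t)|+|J'(-t)|\le C|J(0)|\exp\int_0^t\bar u_-(\phi_{-\tau}v)\,d\tau .$$
Since $k$ depends only on the base point, $-X\bar u_-+\bar u_-^2=s^2k$. It follows that
$$X\log(\bar u+\bar u_-)=\bar u_--\bar u .$$
Thus the integrals of $\bar u_-$ and $\bar u$ over any orbit segment differ by a bounded amount. Lemma \ref{harnack} now gives (\ref{growth}).
\end{proof}

\section{The Newton quotient of $U$ as an integral along an orbit}\label{secnewton}

We shall use the results of this section on $SM$ and also on the unit tangent bundle of a surface in $M$. We therefore work under the following hypothesis.
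\begin{itemize}
\item[\bf (B)] $\phi_t$ is a smooth flow, with generator $X$, on a closed Riemannian manifold $Y$. The function $u$ is positive and H\"older, and (\ref{growth}) holds for some $s>1$, with $L$ as in (\ref{defL}). The functions $\cR$ and $\Omega$ are smooth on $Y$, with values in symmetric and skew-symmetric $m\times m$ matrices respectively. Finally, $U$ is a bounded symmetric matrix function, $C^1$ along orbits, such that $U\ge u$ and
\begin{equation}\label{ricB}
XU+[\Omega,U]+U^2=\cR .
\end{equation}
\end{itemize}
As before, $\alpha=2/s$. We write $v_t=\phi_{-t}v$. Let $r_0\le1/2$ be a positive constant smaller than the injectivity radius of $Y$. It will be fixed in Lemma \ref{dist}.

\begin{definition}\label{defN}
For $v\in Y$ and $0<h\le r_0$, put $\rho(t)=he^{sL(v,t)}$. Let $N=N(v,h)\ge0$ be the time at which $\rho(N)=r_0$.
\end{definition}

The function $\rho'/\rho$ is bounded above and away from zero. Hence $N\le C|\log h|$, and for each $\beta>0$
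\begin{equation}\label{geom}
\int_0^N\rho^{\beta}dt\le Cr_0^\beta,\qquad \int_0^\infty\rho^{-\beta}dt\le Ch^{-\beta},\qquad\int_N^\infty\rho^{-\beta}dt\le Cr_0^{-\beta},
\end{equation}
where $C$ depends on $\beta$ but not on $r_0$. Define matrices $Q(t)=Q(v,t)$ by
$$Q'(t)=-(U-\Omega)(v_t)\,Q(t),\qquad Q(0)=I .$$
Since $\Omega$ is skew-symmetric and $U\ge u$,
\begin{equation}\label{Q}
\|Q(t)\|^2\le e^{-2L(v,t)}=(h/\rho(t))^\alpha .
\end{equation}
For $\eta\in T_vY$ put
$$G(\eta)=d\cR(\eta)-[d\Omega(\eta),U(v)] .$$

\begin{proposition}\label{newton}
Assume {\rm(B)} and $\alpha\ge1$. If $\xi\in T_vY$ and $0<h=|\xi|\le r_0$, then
\begin{equation}\label{formula}
U(\exp_v\xi)-U(v)=\int_0^{N(v,h)}Q(t)^T\,G(D\phi_{-t}\xi)\,Q(t)\,dt+O(h^\alpha),
\end{equation}
uniformly in $v$ and $\xi$.
\end{proposition}

We first control the orbits up to time $N$, and then obtain a rough bound for the increment. The next two lemmas hold for all $\alpha\in(0,2)$.

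\begin{lemma}[Distortion up to time $N$]\label{dist}
Let $\Gamma_t(\sigma)=\phi_{-t}(\exp_v\sigma\xi)$ for $0\le\sigma\le1$, where $|\xi|=h$. If $r_0$ is small enough, then for $0\le t\le N$ and all $\sigma$,
$$|L(\Gamma_0(\sigma),t)-L(v,t)|\le1,\qquad|\partial_\sigma\Gamma_t|\le C\rho(t),\qquad|\nabla_\sigma\partial_\sigma\Gamma_t|\le C\rho(t)^2 .$$
\end{lemma}

\begin{proof}
Let $T\le N$ be the largest time such that the first inequality holds on $[0,T]$ for all $\sigma$. By (\ref{growth}) the second one holds on $[0,T]$, with $C$ independent of $r_0$. Let $\vartheta$ be a H\"older exponent of $u$. For $t\le T$ we get
$$|L(\Gamma_0(\sigma),t)-L(v,t)|\le C\int_0^N\rho^\vartheta d\tau\le Cr_0^\vartheta .$$
Fix $r_0$ so that the right side is at most $1/2$. Then $T=N$ by continuity.

For the third inequality, divide $[0,t]$ by points $0=t_0<\dots<t_j=t$ into steps of length $1$, the last one possibly shorter. The curve $\Gamma_0$ is a geodesic, and the maps $\phi_{-\tau}$ with $0\le\tau\le1$ have uniformly bounded second derivatives. By the chain rule, $\nabla_\sigma\partial_\sigma\Gamma_t$ is a sum over $i<j$ of images under $D\phi_{-(t-t_{i+1})}$ of vectors of size $O(\rho(t_i)^2)$. By (\ref{growth}) and the first inequality, these linear maps have norm at most $C\rho(t)/\rho(t_i)$. The sum is therefore at most $C\rho(t)\sum_i\rho(t_i)\le C\rho(t)^2$.
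\end{proof}

\begin{lemma}\label{rough}
If $d(v,w)=h\le r_0$, then $\|U(w)-U(v)\|$ is $O(h^\alpha)$ for $\alpha<1$, is $O(h|\log h|)$ for $\alpha=1$, and is $O(h)$ for $\alpha>1$.
\end{lemma}

\begin{proof}
Write $w=\exp_v\xi$ with $|\xi|=h$, and put $\Delta(t)=U(w_t)-U(v_t)$. The subscripts $v$ and $w$ will mean evaluation at $v_t$ and $w_t$. Subtracting the two copies of (\ref{ricB}) gives
\begin{equation}\label{diff}
-\Delta'+U_w\Delta+\Delta U_v+[\Omega_v,\Delta]=\cR_w-\cR_v-[\Omega_w-\Omega_v,U_w].
\end{equation}
The right side is $O(\rho(t))$ on $[0,N]$, by Lemma \ref{dist}. For the Hilbert--Schmidt inner product, $[\Omega_v,\Delta]$ is orthogonal to $\Delta$ and
$$\langle U_w\Delta+\Delta U_v,\Delta\rangle\ge(u_w+u_v)\|\Delta\|^2 .$$
So the solution operator of the homogeneous equation from time $t$ to time $0$ has norm at most $e^{-L(w,t)-L(v,t)}\le C(h/\rho(t))^\alpha$. Since $\Delta(N)$ is bounded,
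$$\|\Delta(0)\|\le Ch^\alpha\Big(1+\int_0^N\rho^{1-\alpha}\,dt\Big).$$
The three cases follow from (\ref{geom}) and $N\le C|\log h|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{newton}]
We keep the notation of the last proof. Equation (\ref{diff}) can be written as
$$-\Delta'+U_v\Delta+\Delta U_v+[\Omega_v,\Delta]=F,$$
where
$$F=\cR_w-\cR_v-[\Omega_w-\Omega_v,U_v]-[\Omega_w-\Omega_v,\Delta]-\Delta^2 .$$
By the definition of $Q$ we have $-(Q^T\Delta Q)'=Q^TFQ$. Hence
\begin{equation}\label{exact}
\Delta(0)=\int_0^NQ^TFQ\,dt+Q(N)^T\Delta(N)Q(N).
\end{equation}
The last term is $O(h^\alpha)$ by (\ref{Q}).

Fix $\beta\in(\alpha,2)$. As $\alpha\ge1$, Lemma \ref{rough} shows that $U$ is $\beta/2$-H\"older. So $\|\Delta(t)\|\le C\rho(t)^{\beta/2}$ on $[0,N]$. Taylor's formula along $\Gamma_t$ and Lemma \ref{dist} give
$$\cR_w-\cR_v=d\cR(D\phi_{-t}\xi)+O(\rho^2),\qquad\Omega_w-\Omega_v=d\Omega(D\phi_{-t}\xi)+O(\rho^2).$$
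Therefore $F=G(D\phi_{-t}\xi)+O(\rho^\beta)$. By (\ref{Q}) and (\ref{geom}), this error contributes at most
$$Ch^\alpha\int_0^N\rho^{\beta-\alpha}dt=O(h^\alpha)$$
to (\ref{exact}).
\end{proof}

\section{Proof of the regularity estimates}

We begin by putting (\ref{ric}) in the form (B). Let $\mathcal N$ be the bundle over $SM$ with fibres $v^\perp$. Choose a bundle $\mathcal N'$ such that $\mathcal N\oplus\mathcal N'$ is trivial, and give $\mathcal N'$ a Euclidean metric and a metric connection. In a global orthonormal frame of the sum, covariant differentiation along the flow has the form $X+\Omega$, with $\Omega$ smooth and skew-symmetric.

On $\mathcal N'$ let $\cR$ act as the smooth scalar $\kappa_0=\operatorname{tr}(\cR|_{\mathcal N})/(\dim M-1)$. Let $U$ act there as the positive bounded solution of $Xy+y^2=\kappa_0$. Then (\ref{ricB}) holds and $k\le\cR\le s^2k$ on the whole sum. The proof of Lemma \ref{comp} gives $u\le U\le\bar u$ there. By Proposition \ref{rates}, (B) holds on $Y=SM$. The original operator is the restriction of the extended one to a smooth subbundle, so it suffices to estimate the extended one.

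\begin{proof}[Proof of Theorem \ref{main}]
For $\alpha<1$ this is Lemma \ref{rough}.

Suppose $\alpha=1$. The integrand in (\ref{formula}) is linear in $\xi$, and the time $N(v,h)$ is the same for $\xi$ and $-\xi$. Adding the two formulas, we get
$$U(\exp_v\xi)+U(\exp_v(-\xi))-2U(v)=O(|\xi|).$$
In a chart, $\exp_v\xi$ differs from $v+\xi$ by $O(|\xi|^2)$. Since $U$ is $1/2$-H\"older by Lemma \ref{rough}, it follows that $U\in\Lambda_1$.

Suppose $\alpha>1$. By (\ref{growth}) and (\ref{Q}), the integrand in (\ref{formula}) is $O(h^\alpha\rho^{1-\alpha})$ for all $t\ge0$. By (\ref{geom}),
$$\Psi_v\xi=\int_0^\infty Q(t)^T\,G(D\phi_{-t}\xi)\,Q(t)\,dt$$
defines a uniformly bounded family of linear maps, and the integral over $[N,\infty)$ is $O(h^\alpha)$. So in a chart
$$U(x+y)=U(x)+\Psi_xy+O(|y|^\alpha),$$
uniformly in $x$. Thus $U$ is differentiable, with derivative $\Psi$. For $|y'|=|y|$, compute $U(x+y+y')$ from the expansions at $x$ and at $x+y$. This gives $(\Psi_{x+y}-\Psi_x)y'=O(|y|^\alpha)$, so $\Psi$ is $(\alpha-1)$-H\"older.
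\end{proof}

\begin{proof}[Proof of Corollary \ref{corhp}]
Here $2\sqrt a>1$, so the bundles are $C^1$. A foliation with $C^1$ tangent bundle is $C^1$, by the Frobenius theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Part (i) is contained in Lemma \ref{rough}. For part (ii), rescale so that $-4\le K\le-1$, and take $k=1$ and $s=2$. Then
$$u=1,\qquad 1\le U\le2,\qquad\cR\ge1,\qquad|D\phi_{-t}\xi|\le Che^{2t}.$$
Fix $v$ and a unit vector $e\in\R^m$. Put $J(t)=Q(t)e$ and $j=J/|J|$, and let
$$\delta(t)=\langle(U(v_t)-1)j,j\rangle\in[0,1],\qquad\kappa(t)=\langle(\cR(v_t)-1)j,j\rangle\ge0 .$$
Then $|J(t)|^2=e^{-2t}W(t)$, where $W(t)=\exp(-2\int_0^t\delta)$.

We claim that, for $\eta$ tangent to $SM$ at $v_t$,
\begin{equation}\label{sqrt}
|\langle G(\eta)j,j\rangle|\le C|\eta|\,(\sqrt\kappa+\sqrt\delta).
\end{equation}
A nonnegative function $f$ on a closed manifold whose Hessian is bounded by $A$ satisfies $|df|^2\le2Af$. This is Glaeser's inequality, and it follows from Taylor's formula along geodesics. Apply it to $f=\langle(\cR(\cdot)-1)j,j\rangle$, with the vector $j$ held fixed. We obtain $|\langle d\cR(\eta)j,j\rangle|\le C|\eta|\sqrt\kappa$. Next, $d\Omega(\eta)$ is skew-symmetric, so
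$$\langle[d\Omega(\eta),U]j,j\rangle=-2\langle(U-1)j,\,d\Omega(\eta)j\rangle .$$
Since $0\le U-1\le1$, we have $|(U-1)j|^2\le\delta$. This proves (\ref{sqrt}).

By (\ref{ricB}) and the definition of $Q$ we have $-\langle UJ,J\rangle'=\langle(\cR+U^2)J,J\rangle$. Using $|Uj|\ge1+\delta$, we find
$$-\delta'=1+\kappa+|Uj|^2-2(1+\delta)^2\ge\kappa-2\delta-\delta^2\ge\kappa-3\delta .$$
Since $(W^2)'=-4\delta W^2\le0$, an integration by parts gives
$$\int_0^N\delta W^2dt\le\frac14,\qquad\int_0^N\kappa W^2dt\le\int_0^N(3\delta-\delta')W^2dt\le\frac34+1 .$$
Proposition \ref{newton}, (\ref{sqrt}) and the Cauchy--Schwarz inequality now yield
\begin{align*}
|\langle(U(\exp_v\xi)-U(v))e,e\rangle|&\le Ch\int_0^N(\sqrt\kappa+\sqrt\delta)\,W\,dt+Ch\\
&\le Ch(\sqrt N+1).
\end{align*}
The matrices are symmetric, $e$ is arbitrary and $N\le C|\log h|$, so (ii) follows.
\end{proof}

\section{Optimality of the modulus of continuity}

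Let $M_0$ be a compact orientable hyperbolic $3$-manifold whose boundary $S$ is nonempty, connected and totally geodesic. Examples can be found in \cite{km}. Let $M$ be the double of $M_0$. Given $s>1$, let $g_S$ be the multiple of the boundary metric that has curvature $-s^2$.

\begin{proposition}\label{metric}
For each $s>1$ there is $\varepsilon_0>0$ with the following property. Let $\psi$ and $\epsilon$ be smooth functions on $S$ with $C^4$ norms less than $\varepsilon_0$, and let $K_S$ be the curvature of $e^{2\psi}g_S$. Then $M$ has a smooth metric of negative curvature such that:
\begin{itemize}
\item[(i)] $S$ is the fixed set of an isometric reflection, and its induced metric is $e^{2\psi}g_S$;
\item[(ii)] at $p\in S$, every plane containing the normal to $S$ has curvature $-(1+\epsilon(p))$;
\item[(iii)] at each point of $M$, either $1<|K|<s^2$ for all planes, or there is $p\in S$ such that $1+\epsilon(p)\le|K|\le|K_S(p)|$ for all planes.
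\end{itemize}
\end{proposition}

\begin{proof}
We first treat the case $\psi=\epsilon=0$. Suppose that $S$ has a collar of width $r_1$ in $M_0$, and put $w_1=\cosh^2r_1$. Rescale $M_0$ to have curvature $-c^2$, where $c<s$ is close to $s$. The metric on the collar becomes
$$dx^2+f_c(x)^2g_S,\qquad f_c(x)=(s/c)\cosh cx,$$
and $w_1$ is an interior point of the range of $f_c^2$ there.

For $c$ close to $s$ we have $1<(c^2w_1-s^2)/(w_1-1)<s^2$. So there is a smooth function $\Theta$ on $\R$ with
\begin{gather*}
\Theta(1)=s^2,\qquad\Theta'(1)=1,\qquad\Theta''(1)>0,\\
1<\Theta'(w)<s^2\ \text{ for }w>1,\qquad\Theta(w)=c^2w\ \text{ for }w\ge w_1 .
\end{gather*}
Let $f$ be the solution of $f''=\Theta'(f^2)f$ with $f(0)=1$ and $f'(0)=0$. It is even and convex, and $(f')^2+s^2=\Theta(f^2)$. Since $(f_c')^2+s^2=c^2f_c^2$, the function $f$ is a translate of $f_c$ on each component of $\{f^2\ge w_1\}$. In the double we may therefore replace the region $\{f_c^2\le w_1\}\times S$ by $\{f^2\le w_1\}\times S$, with the metric $dx^2+f^2g_S$. The result is a smooth metric $g_0$ on $M$.

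In the inserted region, the planes containing $\partial_x$ have curvature $-\Theta'(f^2)$. The planes orthogonal to $\partial_x$ have curvature $-\Theta(f^2)/f^2$, and all other sectional curvatures lie between these two. Hence $1<|K|<s^2$ on $M\setminus S$.

For general $\psi$ and $\epsilon$, choose an even cutoff function $\zeta(x)$, supported inside the inserted region and equal to $1$ near $0$. Replace the metric in that region by
$$dx^2+F^2g_S,\qquad F(x,p)=f(x)\exp\Big(\zeta(x)\big(\psi(p)+\tfrac12x^2\epsilon(p)\big)\Big).$$
Then (i) holds. So does (ii), because the planes containing $\partial_x$ have curvature $-F_{xx}/F$. The new metric tends to $g_0$ in $C^4$ as $\varepsilon_0\to0$.

In dimension three there is a symmetric operator $B$ such that $-K(n^\perp)=\langle Bn,n\rangle$ for unit vectors $n$. Identify the tangent space at $(x,p)$ isometrically with $\R\oplus(T_pS,g_S)$, by rescaling the second factor by $F$. Write $B$ in blocks $B_{11},B_{12},B_{22}$. By the reflection symmetry, $B_{11}$ and $B_{22}$ are even in $x$ and $B_{12}$ is odd. At $x=0$ we have $B_{11}=|K_S|$ and $B_{22}=(1+\epsilon)I$. For the metric $g_0$ we have $B_{12}=0$ and
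$$B_{11}=s^2-(s^2-1)x^2+O(x^4),\qquad B_{22}=\big(1+\Theta''(1)x^2+O(x^4)\big)I .$$
The blocks depend continuously in $C^2$ on the metric in $C^4$. So there are $x_0,c_0>0$ such that, for small $\varepsilon_0$ and $|x|\le x_0$, we have $|B_{12}|\le c_0|x|$ and
\begin{align*}
B_{11}-(1+\epsilon)&\ge c_0,&B_{22}-(1+\epsilon)&\ge c_0x^2,\\
|K_S|-B_{11}&\ge c_0x^2,&|K_S|-B_{22}&\ge c_0 .
\end{align*}
Here $\epsilon$ and $K_S$ are evaluated at $p$. Completing the square shows that $B-(1+\epsilon)$ and $|K_S|-B$ are positive semidefinite. This is the second alternative in (iii). Outside $\{|x|<x_0\}$, the first alternative holds for $g_0$ on a compact set, so it persists when $\varepsilon_0$ is small.
\end{proof}

Fix such a metric. The surface $S$ is totally geodesic, and its unit normal $\nu$ is parallel along it. For $v$ in the unit tangent bundle $T^1S$, the operators $\cR(v)$ and $U(v)$ commute with the reflection. Hence $U(v)\nu=q(v)\nu$, where $q$ is positive and bounded and
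\begin{equation}\label{qeq}
Xq+q^2=1+\epsilon\qquad\text{on }T^1S .
\end{equation}
The value $q(v)$ is a smooth function of $E^u(v)$. So $q$ inherits the regularity of $E^u$, and
\begin{equation}\label{qmu}
|q(v)-q(w)|\le C\mu(h)\qquad\text{if $v,w\in T^1S$ are at distance at most $h$.}
\end{equation}

\begin{lemma}[Newton quotients at closed geodesics]\label{closed}
Suppose that $|K_S|\le4(1+\epsilon)$ on $S$. Let $\gamma$ be a simple closed geodesic of $S$ along which $K_S=-4$, and let $y$ be the signed distance to $\gamma$. Put $v=\dot\gamma(0)$. For $0<h\le r_0$ there is $w\in T^1S$, at distance $h$ from $v$, such that
$$\frac{q(w)-q(v)}{h}=\frac1{\sqrt5}\int_0^N\exp\Big(-2\int_0^t(q(v_\tau)-1)\,d\tau\Big)\,\partial_y\epsilon(\gamma(-t))\,dt+O(1),$$
where $N=\frac12\log(r_0/h)$. Neither $r_0$ nor the error bound depends on $\gamma$.
\end{lemma}

\begin{proof}
Apply Section \ref{secrates} to the surface $S$, with $k=|K_S|/4$ and $s=2$. Since $1+\epsilon\ge k$, the argument of Lemma \ref{comp} gives $q\ge u$. So (B) holds on $Y=T^1S$, with the Sasaki metric, for
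$$m=1,\qquad\Omega=0,\qquad\cR=1+\epsilon,\qquad U=q .$$
Along $\gamma$ we have $u=1$, and hence $N(v,h)=\frac12\log(r_0/h)$. Let $\xi$ be the vector given by the stable Jacobi field $J(t)=5^{-1/2}he^{-2t}\partial_y$. Then $|\xi|=h$ and
$$G(D\phi_{-t}\xi)=5^{-1/2}he^{2t}\partial_y\epsilon(\gamma(-t)),\qquad Q(t)^2=\exp\Big(-2\int_0^tq(v_\tau)\,d\tau\Big).$$
Take $w=\exp_v\xi$ and use Proposition \ref{newton} with $\alpha=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(i)]
Let $s=2$, and let $\gamma$ be a simple closed geodesic of $g_S$. Choose a smooth function $\psi_0$ that equals $y^3$ near $\gamma$. For small $\tau>0$ put $\psi=\tau\psi_0$ and $\epsilon=|K_S|/4-1$. Proposition \ref{metric} applies, and by its part (iii) the resulting metric is pointwise $1/4$-pinched.

The curve $\gamma$ is still a geodesic, since $\psi$ and $d\psi$ vanish on it. Near $\gamma$,
$$|K_S|=e^{-2\psi}(4+\Delta_{g_S}\psi)=4+6\tau y+O(y^2).$$
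So along $\gamma$ we have $K_S=-4$, $\epsilon=0$, $q=1$ and $\partial_y\epsilon=3\tau/2$. Lemma \ref{closed} gives
$$\frac{q(w)-q(v)}{h}=\frac{3\tau}{4\sqrt5}\,|\log h|+O(1),$$
and (\ref{qmu}) completes the proof.
\end{proof}

Under absolute pinching we need $\epsilon\ge0$. Then $d\epsilon$ vanishes wherever $\epsilon$ does, and this obstruction at a single closed geodesic disappears. We use infinitely many closed geodesics instead.

\begin{lemma}\label{isolated}
There are simple closed geodesics $\gamma_n$ of $g_S$ and points $p_n\in\gamma_n$, for $n\ge1$, such that $p_n$ is not in the closure of $\bigcup_{l\ne n}\gamma_l$.
\end{lemma}

\begin{proof}
On a closed hyperbolic surface, geodesic laminations are nowhere dense and form a compact space for the Hausdorff distance \cite[Chapter 3]{cb}. So some sequence of distinct simple closed geodesics $\gamma_n$ converges to a lamination $\mathcal L$. As $\mathcal L$ has only finitely many closed leaves, we may assume that no $\gamma_n$ is a leaf.

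Then $\gamma_n\not\subset\mathcal L$, since otherwise the leaves crossing $\gamma_n$ would fill an open set. Thus $\gamma_n\setminus\mathcal L$ contains an arc. Each $\gamma_l$ with $l\neq n$ meets this arc in finitely many points. Choose $p_n$ in the arc and outside $\mathcal L\cup\bigcup_{l\ne n}\gamma_l$, which is a closed set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
Let $s=2$ and $\psi=0$. Take $\gamma_n$ and $p_n$ from Lemma \ref{isolated}, and let $y_n$ be the signed distance to $\gamma_n$. Choose a smooth function $\chi_n\ge0$ with $\chi_n(p_n)>0$ and with $\partial_{y_n}\chi_n=0$ on $\gamma_n$. We require its support to be a small disc around $p_n$, on which $y_n$ is smooth and which misses every $\gamma_l$ with $l\ne n$. After multiplying $\chi_n$ by a small constant, we have
$$\|(y_n+\tau)^2\chi_n\|_{C^{n+4}}\le2^{-n-1}\varepsilon_0\qquad\text{for all }\tau\in[0,1].$$
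Let $\theta_n>0$ be the mean value of $\chi_n$ on $\gamma_n$. Now choose a multiple $N_n$ of the length of $\gamma_n$, so large that
\begin{equation}\label{choice}
N_n\ge n,\qquad\theta_nN_n\ge n,\qquad\omega(h)\le\sqrt{\theta_n}/n\ \text{ for }h\le e^{-2N_n}.
\end{equation}
Put $\tau_n=(\theta_nN_n)^{-1/2}$ and
$$\epsilon=\sum_{n\ge1}(y_n+\tau_n)^2\chi_n .$$
This function is smooth and nonnegative, and its $C^4$ norm is less than $\varepsilon_0$. Proposition \ref{metric} gives a metric with $-4\le K\le-1$. In particular $1\le q\le2$.

Along $\gamma_n$ only the $n$th term contributes to $\epsilon$ and $d\epsilon$. Therefore
$$\int_0^{N_n}\epsilon(\gamma_n(-t))\,dt=\tau_n^2\theta_nN_n=1,\qquad\partial_{y_n}\epsilon=\frac{2\epsilon}{\tau_n}\ \text{ on }\gamma_n .$$
Equation (\ref{qeq}) gives $2(q-1)\le\epsilon-Xq$. Hence, for $v=\dot\gamma_n(0)$ and $t\le N_n$,
$$2\int_0^t(q(v_\tau)-1)\,d\tau\le2 .$$
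Apply Lemma \ref{closed} with $h_n=r_0e^{-2N_n}$. Together with (\ref{qmu}) it gives
$$C\,\frac{\mu(h_n)}{h_n}\ge\frac{2e^{-2}}{\sqrt5}\sqrt{\theta_nN_n}-C,$$
with $C$ independent of $n$. Since $|\log h_n|=2N_n+O(1)$, it follows from (\ref{choice}) that
$$\frac{\mu(h_n)}{\omega(h_n)\,h_n\sqrt{|\log h_n|}}\ge\frac nC$$
for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(iii)]
Let $s=a^{-1/2}\ne2$ and $\psi=0$. Let $\gamma$ be a simple closed geodesic of $S$, of length $\ell$. Let $\tilde\gamma$ be another geodesic, whose initial vector lies in the strong stable leaf of $\dot\gamma(0)$ in $T^1S$. Choose a small function $\epsilon\ge0$ that vanishes near $\gamma$ and is positive at some point of $\tilde\gamma$. Proposition \ref{metric} gives a metric with $-s^2\le K\le-1$.

We have $q=1$ along $\gamma$. Along $\tilde\gamma$ we have $q>1$ and $q'=1-q^2$ for all large $t$, so $q-1$ is comparable to $e^{-2t}$ there. The velocity vectors of $\tilde\gamma$ at the times $i\ell$, $i\in\mathbb N$, lie on the strong stable leaf of $\dot\gamma(0)$. This leaf is a smooth curve, and their distances $h_i$ from $\dot\gamma(0)$ along it are comparable to $e^{-si\ell}$. So at these points $q-1$ is comparable to $h_i^\alpha$, where $\alpha=2/s\ne1$.

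If $\alpha<1$, this rules out every H\"older exponent larger than $\alpha$. If $1<\alpha<\beta<2$ and $q\in\Lambda_\beta$, the derivative of $q$ along the leaf must vanish at $\dot\gamma(0)$. Then $q-1=O(h_i^\beta)$ at these points, which is again a contradiction.
\end{proof}

\end{document}
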